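# Resolution is not weakly automatable unless lattice problems have subexponential algorithms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We answer two long-standing questions about Resolution and Res(2), under standard lattice assumptions. No proof system that simulates Resolution, or even tree-like Resolution, is automatable, and Res(2) does not have feasible interpolation.

A worst-case assumption suffices. If tree-like Resolution is weakly automatable, then the distance to an $n$-dimensional lattice can be approximated within $O(n^{3/2})$ in deterministic time $2^{\tilde O(n^{2/3})}$, and Learning with Errors can be solved in time $2^{\tilde O(\sqrt n)}$. The second reduction nearly matches the quasipolynomial proof-search algorithm of Beame and Pitassi. For general Resolution we also give a reduction from Learning Parity with Noise.

## 1. Introduction

Dantchev and Martin [DM] showed that relativizing a principle to an unknown unary predicate separates Res(2) exponentially from Resolution. The main open question about these two systems is whether they also differ computationally. Resolution has feasible interpolation [Kr]. Does Res(2)?

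Atserias and Bonet [AB] showed that this is a question about proof search. A proof system is *automatable* if its refutations can be found in time polynomial in the size of the formula and of its shortest refutation. It is *weakly automatable* if some automatable system simulates it. They proved that Res(2) has feasible interpolation if and only if Resolution is weakly automatable.

Equivalently [AB, Pu], the question is whether an efficient algorithm of any kind can tell satisfiable formulas from formulas with short Resolution refutations. It is described in [ACG] as "one of the major open problems in the field".

### Previous results

- **Strong systems.** Under cryptographic assumptions, weak automatability fails for Extended Frege [KP] and $\mathrm{TC}^0$-Frege [BPR]. Under subexponential assumptions it fails for Frege of sufficiently large constant depth [BDGMP]. The last two results were obtained from Learning with Errors in [ACG]. The recent preprint [X1] gives lattice-based hardness of finding cutting-planes refutations.
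- **Search within Resolution.** Following [AR], Atserias and Müller [AM] proved that automating Resolution is NP-hard. Tree-like Resolution is automatable in time $N^{O(\log N)}$ [BP], and time $N^{o(\log N)}$ would refute the Exponential Time Hypothesis [dR]. These lower bounds apply only to algorithms that output proofs in the given system.
- **Weak automatability of Resolution.** It would put parity games in polynomial time [BPT]. This is limited evidence, since parity games are not generally believed to be hard.
- **Res(2).** It lacks *monotone* feasible interpolation [AB] and the feasible disjunction property [Ga].

### New results

Logarithms are to base 2, and $|a|_q$ is the distance from $a$ to $q\mathbb Z$. We use three problems.

**GapCVP.** The input, of bit length $\ell$, is a rational basis of a full-rank lattice $L\subset\mathbb R^n$ and a rational point $t$. Distinguish $\operatorname{dist}(t,L)\le1$ from $\operatorname{dist}(t,L)>12n^{3/2}$.

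**LWE.** Let $2\le q\le n^{O(1)}$ and $m=\lceil (n+1)\log q\rceil+n$. Let $\chi$ be any distribution on $\mathbb Z_q$ with $\Pr_{e\sim\chi}[|e|_q>q/(4m)]=o(1/m)$. For uniform $A\in\mathbb Z_q^{m\times n}$ and $s\in\mathbb Z_q^n$, and $e\sim\chi^m$, distinguish $(A,As+e)$ from uniform with advantage $1-o(1)$. This covers, for example, prime $q\approx n^3$ with Gaussian noise of width $n$, where Regev's worst-case reduction [Re] applies.

**LPN.** Let $A\in\mathbb F_2^{3n\times n}$ and $s\in\mathbb F_2^n$ be uniform, and let the bits of $e$ be independently 1 with probability $1/(10\sqrt n)$. Distinguish $(A,As+e)$ from uniform with advantage at least $1/n$. This is the noise regime of Alekhnovich's cryptosystem [Al].

To our knowledge, the best algorithms take time $2^{n^{1-o(1)}}$ for GapCVP and for LWE with the example parameters, and time $2^{\Theta(\sqrt n)}$ for LPN.

**Theorem 1.** *If tree-like Resolution is weakly automatable, then*

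*(a) GapCVP is solvable in deterministic worst-case time $2^{O(n^{2/3}\log^2\ell)}$;*

*(b) LWE is solvable in time $2^{O(\sqrt n\log^{3/2}n)}$.*

*If Resolution is weakly automatable, then (a) and (b) hold, and also*

*(c) LPN is solvable in randomized time $2^{O(n^{1/4}\log n)}$.*

So if either (a) or (b) is false, no system that simulates tree-like Resolution is automatable. This covers Res($d$), Res(log), Resolution over parities, Sum-of-Squares, and Frege of every depth.

**Theorem 2.** *If Res(2) has feasible interpolation, even by non-uniform circuits, then GapCVP and LWE have circuits of the sizes in (a) and (b).*

Both theorems rest on the hardness of the following promise problem.

**Gap.** The input is $(F,1^N)$, where $F$ is a 3-CNF with at most $N$ clauses in the variables $x_1,\dots,x_N$. Accept if $F$ is satisfiable. Reject if $F$ has a refuting decision tree of depth at most $\log N$.

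Exhaustive search solves Gap in time $N^{O(\log N)}$. This is nearly optimal.

**Theorem 3.** *If Gap is solvable in time $N^{O((\log N)^{1-\varepsilon})}$ for some $0<\varepsilon<1$, then LWE is solvable in time $2^{O(n^{1-\varepsilon/2}\log^3n)}$.*

Thus, if LWE requires time $2^{n^{1-o(1)}}$, the algorithm of [BP] is essentially the best possible, even among algorithms that may output proofs in any system.

Hardness persists when the contradiction is confined to logarithmically many clauses.

**Theorem 4.** *Suppose that satisfiable 3-CNFs $F$ can be distinguished from those containing an unsatisfiable set of at most $\kappa$ clauses in time $2^{O(\kappa)}|F|^{O(1)}$. Then LWE is solvable in time $2^{O(n^{2/3}\log n)}$.*

**On the assumptions.** Some assumption is necessary, because P = NP makes every system automatable. A many-one NP-hardness proof for Gap would imply NP = coNP. Our assumptions are stronger than polynomial hardness, which reflects the quasipolynomial upper bound for Gap. We do not rule out that general Resolution is weakly automatable in quasipolynomial time.

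### The idea

A short dual vector certifies that a point is far from a lattice. Checking the certificate means adding up linear constraints, and the partial sums are linear forms that only the holder of the certificate knows.

We split the coordinates into about $\sqrt n$ blocks and give the formula a variable for *every* linear form on *one* block. The formula does not depend on the certificate, yet each secret partial sum can be read from about $\sqrt n$ of these variables. A binary search along the partial sums then finds a violated constraint.

Block splitting is an old device. It underlies the depth-three circuits for parity and the simulation in [BDGMP]. There are also counterparts in learning theory: hardness of learning logarithmic juntas is derived in [ABW] from planted combinatorial assumptions, and in the recent preprint [X2] from LWE with the same threshold exponent $1/2$. Our setting requires more than evaluating a secret function. The variable values are adversarial, and a short proof must expose an inconsistency in every assignment.

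## 2. Preliminaries

A *refuting decision tree* for a CNF $F$ queries variables and labels each leaf with a clause of $F$ falsified by the answers leading to it. As is standard, a tree of depth $D$ gives a tree-like Resolution refutation with fewer than $2^{D+1}$ clauses.

Lines of Res($d$) are disjunctions of *terms*, which are conjunctions of at most $d$ literals. As in [DM], the rules are $\wedge$-introduction, cut, and weakening (adding a term, or deleting literals from a term). Resolution is Res(1).

Suppose a system $P$ is weakly automatable. Given $(F,1^S)$, run the automating algorithm of the simulating system for a suitable polynomial number of steps, and reject if it outputs a valid refutation. This accepts all satisfiable formulas and rejects all formulas with a $P$-refutation of size at most $S$. In particular:

> If tree-like Resolution, or any system simulating it, is weakly automatable, then Gap is solvable in polynomial time.

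## 3. The main reduction

An *interval system* consists of $m$ constraints on $x\in\mathbb Z_q^n$:
$$|\langle g_j,x\rangle-b_j|_q\le r_j\qquad(j\in[m]),$$
where $g_j\in\mathbb Z_q^n$, $b_j\in\mathbb Z_q$, and the radii $r_j$ are nonnegative integers.

A *cancellation* of length $p$ is a sequence $j_1,\dots,j_p$, with repetitions allowed, such that
$$\sum_\tau g_{j_\tau}=0\ \text{ in }\mathbb Z_q^n
\qquad\text{and}\qquad
\Big|\sum_\tau b_{j_\tau}\Big|_q>\sum_\tau r_{j_\tau}.$$
By the triangle inequality, a system with a cancellation has no solution.

**Lemma 5.** *Given an interval system and $1\le k\le n$, one can construct a 3-CNF $F$ with $O\big(k\log q\,(m+q^{2\lceil n/k\rceil})\big)$ clauses, in time polynomial in this bound and the input length, such that:*

1. *If the system has a solution, then $F$ is satisfiable.*
2. *If the system has a cancellation of length $p$, then $F$ has a refuting decision tree of depth $O(k\log q\log(2p))$. Moreover, $F$ contains an unsatisfiable set of $O(pk\log q)$ clauses.*

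*Proof.* Partition $[n]$ into $k$ blocks of size at most $\lceil n/k\rceil$. For $u\in\mathbb Z_q^n$, let $u^{i}$ agree with $u$ on block $i$ and be zero elsewhere.

For each $\lambda\in\mathbb Z_q^n$ supported within one block, introduce a string $y_\lambda$ of $\lceil\log q\rceil$ Boolean variables, read as an integer modulo $q$. For arbitrary $u\in\mathbb Z_q^n$, use the abbreviation
$$Y(u)=\sum_{i=1}^k y_{u^i}\pmod q.$$
Impose the following constraints:

- $\mathrm{Add}(\lambda,\mu)$: $\ y_\lambda+y_\mu\equiv y_{\lambda+\mu}\pmod q$, for all $\lambda,\mu$ supported within the same block.
- $\mathrm{Ax}(j)$: $\ |Y(g_j)-b_j|_q\le r_j$, for all $j\in[m]$.

Each Add constraint has a fan-in-two circuit of size $O(\log q)$. Each Ax constraint has one of size $O(k\log q)$. Encode each circuit as a 3-CNF, with fresh gate variables and a unit clause asserting its output. Let $F$ be the union of these encodings. The size bound follows.

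If $x$ solves the system, set $y_\lambda=\langle\lambda,x\rangle$ and evaluate the gates. Then $Y(u)=\langle u,x\rangle$ for all $u$, so $F$ is satisfied.

Now let $j_1,\dots,j_p$ be a cancellation. For $0\le\tau\le p$, put
$$u_\tau=\sum_{\sigma\le\tau}g_{j_\sigma},\qquad
\beta_\tau=\sum_{\sigma\le\tau}b_{j_\sigma},\qquad
\rho_\tau=\sum_{\sigma\le\tau}r_{j_\sigma}.$$
These are constants, and the decision tree may depend on them. Given an arbitrary assignment, call $\tau$ *good* if
$$|Y(u_\tau)-\beta_\tau|_q\le\rho_\tau,$$
and *bad* otherwise. This can be tested with at most $k\lceil\log q\rceil$ queries. We use two facts.

(i) If $\mathrm{Add}(0,0)$ holds, then $y_0\equiv0$, and so $Y(0)=0$. Since $u_0=u_p=0$, the index $0$ is good and the index $p$ is bad.

(ii) Suppose that $\tau-1$ is good and that the $k+1$ constraints
$$\mathrm{Ax}(j_\tau),\qquad \mathrm{Add}(u_{\tau-1}^i,g_{j_\tau}^i)\quad(i\in[k])\tag{1}$$
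hold. Then $Y(u_\tau)=Y(u_{\tau-1})+Y(g_{j_\tau})$, so $\tau$ is good by the triangle inequality.

The tree first queries all variables in the encoding of $\mathrm{Add}(0,0)$, and stops if a clause is false. Otherwise, by (i), a binary search with $\lceil\log p\rceil$ tests finds $\tau$ such that $\tau-1$ is good and $\tau$ is bad. By (ii), one of the constraints (1) fails. The tree queries all $O(k\log q)$ variables in their encodings and finds a false clause. This proves the depth bound.

The tree uses only clauses from $\mathrm{Add}(0,0)$ and from the constraints (1) for $\tau\in[p]$. These $O(pk\log q)$ clauses are therefore unsatisfiable. ∎

Taking $k=\lceil\sqrt{n/\log Q}\,\rceil$ gives the following.

**Corollary 6.** *Let $q,m\le Q$. Distinguishing solvable interval systems in $n$ unknowns from those with a cancellation of length at most $Q$ reduces to one instance of Gap with*
$$\log N=O\big(\sqrt n\log^{3/2}Q+\log^2Q\big).$$
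*The reduction is deterministic and takes time polynomial in $N$ and the input length.*

## 4. Learning with Errors

Given $(A,b)$, form the interval system whose vectors $g_j$ are the rows of $A$, with every radius equal to $\lfloor q/(4m)\rfloor$. If $b=As+e$, then $s$ solves it with probability $1-o(1)$.

**Lemma 7.** *If $(A,b)$ is uniform, then with probability at least $1-2^{1-n}$ the system has a cancellation without repetitions.*

*Proof.* For nonempty $J\subseteq[m]$, let $v_J=\sum_{j\in J}(g_j,b_j)$. Each $v_J$ is uniform in $\mathbb Z_q^{n+1}$. These vectors are pairwise independent: if $j\in J\setminus J'$, then fixing all rows except row $j$ determines $v_{J'}$ and leaves $v_J$ uniform.

Let $Z$ count the sets $J$ with $v_J=(0,\dots,0,\lfloor q/2\rfloor)$. By Chebyshev's inequality,
$$\Pr[Z=0]\le\frac1{\mathbb EZ}=\frac{q^{n+1}}{2^m-1}\le2^{1-n}.$$
Any such $J$ is a cancellation, since its radii sum to at most $q/4<\lfloor q/2\rfloor$. ∎

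**Proof of Theorem 1(b) and Theorem 3.** By Lemma 7 and Corollary 6, LWE reduces to Gap with $\log N=O(\sqrt n\log^{3/2}n)$. Running time $N^{O(1)}$ gives Theorem 1(b). Running time $2^{O((\log N)^{2-\varepsilon})}$ gives Theorem 3. ∎

**Proof of Theorem 4.** Let $k=\lceil n^{1/3}\rceil$, and partition the $m$ constraints into $k$ groups of size at most $\lceil m/k\rceil$. For every subset of a group, add the constraint obtained by summing its vectors, right-hand sides and radii.

The new system has the same solutions and has $2^{O(n^{2/3}\log n)}$ constraints. A cancellation without repetitions becomes a cancellation of length at most $k$. Lemma 5, with the same $k$, gives a formula of size $2^{O(n^{2/3}\log n)}$. In the uniform case, with high probability, it contains an unsatisfiable set of $O(k^2\log q)=O(n^{2/3}\log n)$ clauses. ∎

## 5. Worst-case lattices

Write $L^*=\{w:\langle w,v\rangle\in\mathbb Z\text{ for all }v\in L\}$ for the dual lattice. We use two published results.

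**Block reduction** ([Sc]; see also [GN]). Let $2\le\beta\le n$. Given a rational lattice of rank at most $n$, one can deterministically find a nonzero vector within a factor $\alpha=\beta^{O(n/\beta)}$ of the shortest. The time is $\beta^{O(\beta)}$ times a polynomial in the input length.

**Gaussian tails** ([Ba, Lemma 1.5]). Let $\rho(S)=\sum_{v\in S}e^{-\pi\|v\|^2}$. For every full-rank lattice $L\subset\mathbb R^n$ and every $t$, the points of $L+t$ of norm greater than $\sqrt n$ have total $\rho$-mass at most $2\cdot5^{-n}\rho(L)$.

The next lemma is a standard consequence of the tail bound.

**Lemma 8.** *If $n\ge2$ and $\operatorname{dist}(t,L)>\gamma$, then some $w\in L^*$ satisfies $\|w\|\le n/\gamma$ and $\operatorname{dist}(\langle w,t\rangle,\mathbb Z)\ge1/6$.*

*Proof.* By scaling, assume $\gamma=\sqrt n$. Put $\delta=2\cdot5^{-n}<1/5$. Choose $w\in L^*$ with probability proportional to $e^{-\pi\|w\|^2}$. Poisson summation and the tail bound give
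$$\mathbb E\cos(2\pi\langle w,t\rangle)=\rho(L+t)/\rho(L)\le\delta.$$
The tail bound also gives $\Pr[\|w\|>\sqrt n]\le\delta$. If the cosine exceeded $1/2$ whenever $\|w\|\le\sqrt n$, its expectation would be at least $(1-\delta)/2-\delta>\delta$. So some such $w$ has cosine at most $1/2$, as required. ∎

We next replace the unknown lattice vector by a short string of bits.

**Lemma 9.** *In deterministic time $2^{O(n^{2/3}\log n)}\ell^{O(1)}$, a GapCVP instance can be transformed into vectors $a_1,\dots,a_{n'},t'\in\mathbb Q^n$ of bit length $\ell^{O(1)}$, with $n'=O(n^{4/3}\log n)$, such that:*

- *in the close case, some $x\in\{0,1\}^{n'}$ satisfies $\|\sum_\nu x_\nu a_\nu-t'\|_\infty\le1$;*
- *in the far case, some $w$ satisfies $\|w\|_1\le1/12$, $\langle w,a_\nu\rangle\in\mathbb Z$ for all $\nu$, and $\operatorname{dist}(\langle w,t'\rangle,\mathbb Z)\ge1/6$.*

*Proof.* Use block reduction with $\beta=\lceil n^{2/3}\rceil$, so that $\log\alpha=O(n^{1/3}\log n)$. We construct vectors $c_1,c_2,\ldots\in L^*$ with the following invariant: $c_1,\dots,c_i$ is a basis of $L^*\cap V_i$, where $V_i$ is their span, and its Gram–Schmidt vectors have length at most $\alpha$.

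Given $c_1,\dots,c_i$ with $i<n$, project $L^*$ onto $V_i^\perp$. Find an $\alpha$-approximate shortest vector of the projected lattice, and divide it by an integer to make it primitive. If its length exceeds $\alpha$, stop.

Otherwise lift it to $c_{i+1}\in L^*$, and subtract integer multiples of the earlier vectors so that its Gram–Schmidt coefficients lie in $[-1/2,1/2]$. Primitivity preserves the invariant, and
$$\|c_{i+1}\|\le R:=\lceil\sqrt n\,\alpha\rceil.$$
The $c_i$ are vectors of $L^*$ of norm at most $R$, so they have polynomial bit length. Each projected lattice is generated by the projections of the original dual basis, so it too has a description of polynomial length.

Let $c_1,\dots,c_r$ be the final sequence and $V$ its span. Either $r=n$, or all nonzero vectors of the last projected lattice are longer than 1. In both cases,
$$\text{every }w\in L^*\text{ with }\|w\|\le1\text{ is an integer combination of }c_1,\dots,c_r.\tag{2}$$

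Let $\Pi$ be the orthogonal projection onto $V$. Let $d_1,\dots,d_r\in V$ satisfy $\langle c_i,d_j\rangle=\delta_{ij}$. Put
$$o_i=\lfloor\langle c_i,t\rangle\rfloor-R,\qquad t'=\Pi t-\sum_i o_id_i,\qquad h=\lceil\log(2R+2)\rceil.$$
Let the $a_\nu$ be the vectors $2^jd_i$ for $i\in[r]$ and $0\le j<h$. (If $r=0$, use a single zero vector.) Their number is $O(n^{4/3}\log n)$.

Suppose $v\in L$ and $\|v-t\|\le1$. The integers $z_i=\langle c_i,v\rangle$ satisfy $0\le z_i-o_i\le2R+1$, and $\Pi v=\sum_i z_id_i$. Let $x$ list the binary digits of the numbers $z_i-o_i$. Then $\sum_\nu x_\nu a_\nu-t'=\Pi(v-t)$, which has norm at most 1.

In the far case, Lemma 8 gives $w\in L^*$ with $\|w\|\le1/(12\sqrt n)$, and hence $\|w\|_1\le1/12$. By (2), $w$ lies in $V$ and every $\langle w,d_i\rangle$ is an integer. Therefore every $\langle w,a_\nu\rangle$ is an integer, and $\langle w,t'\rangle\equiv\langle w,t\rangle\pmod1$. ∎

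**Proof of Theorem 1(a).** We round the output of Lemma 9 to an interval system with a small modulus. Choose an integer $\Lambda=\ell^{O(1)}$ such that $\Lambda\ge\max(100,n,n')$ and all entries of the $a_\nu$ and of $t'$ have absolute value at most $2^\Lambda$. Let $q=\Lambda^4$.

The system has $n'$ unknowns and two kinds of constraints.

- For each $f=\pm2^{-j}\mathbf e_i$, where $\mathbf e_i$ is a standard basis vector of $\mathbb R^n$ and $1\le j\le2\Lambda$, include the constraint with
$$g_f=\big(\lfloor q\langle f,a_\nu\rangle\rceil\big)_{\nu\le n'},\qquad
b_f=\lfloor q\langle f,t'\rangle\rceil,\qquad
r_f=\lceil q\|f\|_1\rceil+\Lambda.$$
Here $\lfloor\cdot\rceil$ rounds to a nearest integer.
- For each $\nu$, include the *unit constraints* $|x_\nu|_q\le1$ and $|-x_\nu|_q\le1$.

In the close case, the vector $x$ of Lemma 9 solves the system, because the total rounding error in a constraint is at most $(n'+1)/2\le\Lambda$.

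In the far case, truncate the binary expansion of each $|w_i|$ after $2\Lambda$ digits. This gives a set $J$ of at most $2\Lambda^2$ vectors $f$ with
$$\sum_{f\in J}\|f\|_1\le\frac1{12},\qquad \Big\|w-\sum_{f\in J}f\Big\|_\infty\le2^{-2\Lambda}.$$
Truncation changes each of $q\langle w,a_\nu\rangle$ and $q\langle w,t'\rangle$ by at most $qn2^{-\Lambda}\le1$. Rounding contributes at most $|J|/2\le\Lambda^2$ more. So every coordinate of $\sum_{f\in J}g_f$ is within $\Lambda^2+1$ of a multiple of $q$, and
$$\Big|\sum_{f\in J}b_f\Big|_q\ge q/6-\Lambda^2-1.$$

Append at most $\Lambda(\Lambda^2+1)$ unit constraints to make the vector sum exactly zero modulo $q$. This leaves the sum of the right-hand sides unchanged. The radii sum to at most
$$q/12+2\Lambda^2(\Lambda+1)+\Lambda(\Lambda^2+1)\ \le\ q/12+4\Lambda^3\ <\ q/6-\Lambda^2-1.$$
We have obtained a cancellation. Its length and the number of constraints in the system are both at most $q$.

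Corollary 6, with $Q=q$, now reduces GapCVP to Gap with
$$\log N=O\big(\sqrt{n'}\log^{3/2}\ell+\log^2\ell\big)=O(n^{2/3}\log^2\ell).\qquad∎$$

## 6. Interpolation for Res(2)

Feasible interpolation means the following. Suppose $\Phi(z,x)\wedge\Psi(z,y)$ has a refutation of size $S$, where $x,y,z$ are disjoint sets of variables. Then some circuit $I(z)$, of size polynomial in $S$ and the formula size, outputs 1 whenever $\Phi(z,\cdot)$ is satisfiable and 0 whenever $\Psi(z,\cdot)$ is satisfiable.

We use the decision-tree case of the reflection argument of [AB], and include it for completeness. Its conjunctions consist of a selector $R$ and one literal, the same shape as in the relativized upper bounds of [DM].

**Proof of Theorem 2.** Fix $N$ and let $D=\lfloor\log N\rfloor$. For each clause $C$ with at most three literals over $x_1,\dots,x_N$, a variable $z_C$ says that $C$ belongs to the input formula. Let $\Phi$ consist of the clauses $\neg z_C\vee C$. Thus $\Phi(z,\cdot)$ is satisfiable exactly when the input formula is.

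The formula $\Psi$ describes a decision tree with inner nodes $u\in\{0,1\}^{<D}$ and leaves $v\in\{0,1\}^D$. The variable $R_{u,i}$ says that $u$ queries $x_i$, and $T_{v,C}$ says that $v$ is labelled $C$. Write $[x_i\ne b]$ for the literal falsified by $x_i=b$, and $\preceq$ for the prefix order. The clauses of $\Psi$ are
$$\bigvee_iR_{u,i},\qquad \neg R_{u,i}\vee\neg R_{u,i'}\ \ (i\ne i'),\qquad \bigvee_CT_{v,C},\qquad \neg T_{v,C}\vee z_C,$$
together with, for each literal $[x_i\ne b]$ of $C$,
$$\neg T_{v,C}\vee\bigvee_{u:\,ub\preceq v}R_{u,i}.\tag{3}$$
If the input formula has a refuting tree of depth at most $D$, then padding it with dummy queries shows that $\Psi(z,\cdot)$ is satisfiable.

We refute $\Phi\wedge\Psi$ by deriving, for each node $v$ from the leaves upward,
$$E_v=\bigvee_{ub\preceq v}\ \bigvee_i\big(R_{u,i}\wedge[x_i\ne b]\big).$$

*Leaves.* Cutting on $z_C$ gives $\neg T_{v,C}\vee C$. Repeated $\wedge$-introduction with (3) replaces each literal $[x_i\ne b]$ of $C$ by the disjunction of the terms $R_{u,i}\wedge[x_i\ne b]$ with $ub\preceq v$. Weakening gives $\neg T_{v,C}\vee E_v$. Cutting these lines against $\bigvee_CT_{v,C}$ gives $E_v$.

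*Inner nodes.* Fix $u,i,b$. Among the terms of $E_{ub}$ that belong to node $u$, weaken the $i$-th to $[x_i\ne b]$ and each other one to $R_{u,i'}$. Cuts with $\neg R_{u,i}\vee\neg R_{u,i'}$ give
$$E_u\vee\neg R_{u,i}\vee[x_i\ne b].$$
Cut the lines for $b=0$ and $b=1$ to get $E_u\vee\neg R_{u,i}$. Then cut against $\bigvee_iR_{u,i}$ to get $E_u$.

At the root, $E_v$ is empty. The refutation has size $N^{O(1)}$, so feasible interpolation gives polynomial-size circuits for Gap. Composing them with the reductions of Sections 4 and 5 proves the theorem. ∎

## 7. Learning Parity with Noise

Over $\mathbb F_2$, one dual vector does not certify distance from a code, since a single error can spoil it. We use many dual vectors and the weak pigeonhole principle. This is where dag-like proofs are needed.

The formula $\mathrm{PHP}^{2H}_H$ has the pigeon clauses $\bigvee_{h\le H}p_{i,h}$ for $i\le2H$, and the hole clauses $\neg p_{i,h}\vee\neg p_{i',h}$ for $i\ne i'$. Maciel, Pitassi and Woods [MPW] proved that it has a Res($d$) refutation of size $2^{(\log H)^{O(1)}}$ with $d=(\log H)^{O(1)}$.

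Let $n$ be large and set
$$\eta=\frac1{10\sqrt n},\quad U=\lceil0.4\sqrt n\rceil,\quad \Delta=\lceil\log n\rceil,\quad H=U\Delta,\quad K=2H,$$
$$m=2n+1+K\le3n,\qquad k=\lceil n^{1/4}\rceil,\qquad D=d\lceil\log m\rceil.$$

### The formula

Given $A\in\mathbb F_2^{m\times n}$ and $b\in\mathbb F_2^m$, the CNF $G(A,b)$ has the following variables:

- bits $s_1,\dots,s_n$ and $e_1,\dots,e_m$;
- bits $y_{\sigma,\tau}$, for $\sigma\subseteq[m]$ with $|\sigma|\le k$ and $0\le\tau\le n$;
- pointers $\pi_1,\dots,\pi_U$ of $\lceil\log m\rceil$ bits each, intended to list the error positions;
- a variable $X_T$ for each conjunction $T$ of at most $D$ pointer literals.

Its clauses are the direct CNF encodings of the equations over $\mathbb F_2$
$$y_{\sigma,0}=0,\qquad y_{\sigma,\tau}=y_{\sigma,\tau-1}+s_\tau\sum_{j\in\sigma}A_{j\tau},\qquad y_{\sigma,n}=\sum_{j\in\sigma}(b_j+e_j),\tag{4}$$
the usual clauses for the definitions $X_T\leftrightarrow T$, and
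$$\neg e_j\vee\bigvee_{a\le U}X_{[\pi_a=j]}\qquad(j\in[m]).\tag{5}$$
The formula has size $2^{O(k\log n)}$. It is satisfiable whenever $b=As+e$ with $e$ of weight at most $U$.

Call $(A,b)$ *blocked* if there are sets $W_1,\dots,W_K\subseteq[m]$ such that:

- each $W_i$ has at most $k^2$ elements;
- each $j\in[m]$ lies in at most $\Delta$ of the sets;
- for each $i$, the rows of $(A\,|\,b)$ indexed by $W_i$ sum to $(0,\dots,0,1)$.

**Lemma 10.** *If $(A,b)$ is blocked, then $G(A,b)$ has a Resolution refutation of size $2^{O(k\log n)}$.*

*Proof.* Fix $i$, and restrict $e_j=0$ for all $j\in W_i$. Partition $W_i$ into at most $k$ sets $\sigma$ of size at most $k$, and let $Y_\tau=\sum_\sigma y_{\sigma,\tau}$. The equations (4) force $Y_0=0$, $Y_\tau=Y_{\tau-1}$ for every $\tau$, and $Y_n=1$. As in Lemma 5, binary search gives a refuting decision tree of depth $O(k\log n)$.

Undoing the restriction gives a derivation of $\bigvee_{j\in W_i}e_j$ of size $2^{O(k\log n)}$. Resolving with (5) gives
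$$\bigvee_{a\le U}\ \bigvee_{j\in W_i}X_{[\pi_a=j]}.\tag{6}$$

For $j\in W_i$, let $\operatorname{rk}(i,j)=|\{i'\le i:j\in W_{i'}\}|$, which lies in $[\Delta]$. Identify the $H$ holes with $[U]\times[\Delta]$. Interpret $p_{i,(a,c)}$ as the statement
$$\pi_a\in W_i\ \text{ and }\ \operatorname{rk}(i,\pi_a)=c.$$
This depends on only one pointer. Under this interpretation, every hole clause is true for all pointer values.

We now translate the refutation of [MPW]. Replace each term by the disjunction of the variables $X_T$, where $T$ ranges over the complete assignments to the pointers it mentions that make it true. Each line becomes a clause, and the pigeon clauses become exactly (6).

Consider a hole clause or an inference. Its principal terms, namely those not simply copied from a premise, involve $O(D)$ pointer bits. Fix an assignment $\omega$ to these bits, and let $\neg\omega$ be the clause excluding it. For each relevant $T$, weakening a defining clause gives $\neg\omega\vee X_T$ or $\neg\omega\vee\neg X_T$, according to the value of $T$ under $\omega$.

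By soundness, either $\omega$ makes a principal term of the conclusion true, or it makes all principal terms of some premise false. In the first case, weaken the corresponding clause $\neg\omega\vee X_T$. In the second, resolve away the principal variables of that translated premise. Either way we derive the disjunction of $\neg\omega$ and the translated conclusion. Resolving over all $\omega$ gives the translated conclusion itself.

Each line costs $2^{O(D)}$ steps, so the whole translation has size $2^{(\log n)^{O(1)}}$. ∎

### Planting the sets

**Proof of Theorem 1(c).** We plant dual vectors as in [Al]. For $0\le i\le K$, define a distribution $\mathcal D_i$ on $m\times(n+1)$ matrices $(A\,|\,b)$. The first $2n+1$ rows form a uniform matrix $M$. For $i'\le i$, row $2n+1+i'$ is
$$w_{i'}^{\mathsf T}M+(0,\dots,0,1),$$
where the bits of $w_{i'}$ are independently 1 with probability $\eta$. The remaining rows are uniform. In particular, $\mathcal D_0$ is uniform.

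A sample from $\mathcal D_K$ is blocked with probability $1-o(1)$. To see this, take $W_i=\operatorname{supp}(w_i)\cup\{2n+1+i\}$. The row sums are correct by construction. By a Chernoff bound, with high probability all the sets have size at most $\sqrt n\le k^2$. Since $K\eta\le0.09\Delta$, a fixed position lies in more than $\Delta$ sets with probability at most $\binom K\Delta\eta^\Delta\le4^{-\Delta}\le n^{-2}$. A union bound over the positions completes the claim.

Suppose Resolution is weakly automatable. Applying the test of Section 2 to $G(A,b)$ takes time $2^{O(k\log n)}$. Let $\theta$ be its acceptance probability on $m$ LPN samples, and $\theta_i$ its acceptance probability on $\mathcal D_i$. The LPN error has weight at most $U$ with high probability, so $\theta=1-o(1)$. By Lemma 10, $\theta_K=o(1)$.

We build two LPN distinguishers. The first applies the test directly and has signed advantage $\theta-\theta_0$.

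The second takes $2n+1$ samples $(A',b')$. Except with probability $2^{-\Omega(n)}$, the matrix $A'$ has rank $n$. Let the columns of $M$ be a uniformly random basis of its left kernel, and put $z=b'^{\mathsf T}M$. Then $M$ is within statistical distance $2^{-\Omega(n)}$ of uniform. In the LPN case, $z=e^{\mathsf T}M$. In the uniform case, $z$ is uniform and independent of $M$.

Choose $i\in[K]$ at random. Below $M$, put $i-1$ planted rows, then the row $z+(0,\dots,0,1)$, then $K-i$ uniform rows. Up to exponentially small error, this samples $\mathcal D_i$ in the LPN case and $\mathcal D_{i-1}$ in the uniform case. Run the test and negate its answer. The signed advantage is $(\theta_0-\theta_K)/K$, up to an error of $2^{-\Omega(n)}$.

Run the first distinguisher with probability $1/(K+1)$ and the second otherwise. The advantage is at least
$$\frac{\theta-\theta_K}{K+1}-2^{-\Omega(n)}\ge\frac1n,$$
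since $K=O(\sqrt n\log n)$. ∎
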